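\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\g}{\mathsf g}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Sym}{Sym}
\title[Conjugacy in a strong orbit equivalence class]{The Borel complexity of conjugacy in a strong orbit equivalence class and for countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that conjugacy and flip conjugacy of Cantor minimal systems are Borel bireducible with isomorphism of countable graphs inside every strong orbit equivalence class, even when the entropy is fixed at an arbitrary finite value. Conjugacy of free minimal Cantor actions has the same degree for every countably infinite group. For amenable groups, the invariant measures and the entropy can be those of any given free minimal Cantor action. In contrast, conjugacy of minimal subshifts over $\Z$ is not a universal countable Borel equivalence relation.
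\end{abstract}
\maketitle

\section{Introduction}

Let $C=2^{\N}$. A \emph{Cantor minimal system} is a homeomorphism of a Cantor space all of whose orbits are dense. Two systems $T,S$ are \emph{conjugate} if some homeomorphism intertwines them, and \emph{flip conjugate} if $T$ is conjugate to $S$ or to $S^{-1}$. They are \emph{strongly orbit equivalent} if a homeomorphism carries orbits onto orbits and each of its two orbit cocycles has at most one discontinuity. This is equivalent to isomorphism of the crossed product $C^*$-algebras, and it preserves the simplex of invariant measures \cite{GPS}.

An equivalence relation $E$ on a standard Borel space is \emph{Borel reducible} to another such relation $F$ if there is a Borel map $f$ with $x\mathrel Ex'\Leftrightarrow f(x)\mathrel Ff(x')$. We call $E$ \emph{Borel complete} if it and isomorphism of graphs on $\N$ reduce to each other. Our starting point is a theorem of Dai, Deng, Shi, Wu and Yang, which answers a question of Foreman.

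\begin{proposition}[{\cite[Theorem 1.2]{D1}}]\label{prop:source}
Conjugacy of Cantor minimal systems is Borel complete.
\end{proposition}

Restrictions on invariant measures or word growth are left open in \cite[Section 7]{D1}. We show that the degree does not drop when the crossed product and the entropy are both prescribed.

\begin{theorem}\label{thm:soe}
Fix any strong orbit equivalence class of Cantor minimal systems and any $t\in[0,\infty)$. On the systems in this class with topological entropy $t$, both conjugacy and flip conjugacy are Borel complete.
\end{theorem}

For example, both relations are Borel complete on the uniquely ergodic zero-entropy systems that are strongly orbit equivalent to the dyadic odometer. Our second theorem removes the restriction on the acting group. A \emph{$\Gamma$-flow} is a continuous action of $\Gamma$ on a compact metrizable space.

\begin{theorem}\label{thm:groups}
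Let $\Gamma$ be a countably infinite group and $Z$ a free minimal Cantor $\Gamma$-flow. Graph isomorphism has a Borel reduction to conjugacy whose values are free minimal Cantor extensions of $Z$. If $\Gamma$ is amenable, the extensions can be chosen to induce bijections on invariant probability measures and to have the same topological entropy as $Z$.
\end{theorem}

Such a flow $Z$ exists for every $\Gamma$ \cite{GJS}. Hence conjugacy of free minimal Cantor $\Gamma$-flows is always Borel complete.

\subsection{Earlier bounds and the remaining questions}

Kaya showed that pointed conjugacy of Cantor minimal systems is Borel \cite{Kaya}. Without a base point the situation is different. The two results closest to ours, after Proposition~\ref{prop:source}, are the following.

\begin{proposition}
Conjugacy and flip conjugacy of Cantor minimal systems are complete analytic sets of pairs \cite{DGKKK}. Conjugacy of minimal homeomorphisms of compact metrizable spaces is bireducible with the universal orbit equivalence relation of Polish group actions \cite[Theorem 1.1]{D2}.
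\end{proposition}

Theorem~\ref{thm:soe} determines the degree of flip conjugacy. It also gives the following statement, recorded as unknown in \cite[Section 1.1.2]{Buzzi}.

\begin{corollary}
Isomorphism of countably infinite simple amenable groups is Borel complete.
\end{corollary}
\begin{proof}
The commutator subgroup of the topological full group is an infinite simple group and a complete invariant of flip conjugacy \cite{BM}. It is amenable \cite{JM}. Its elements are coded by clopen partitions and integers, so it depends on the system in a Borel way.
\end{proof}

For subshifts over finite alphabets, conjugacy is a countable Borel equivalence relation. Over $\Z$ it is \emph{universal}: every countable Borel equivalence relation reduces to it \cite{Clemens}. Gao asks whether its restriction to minimal subshifts is hyperfinite or universal \cite[Question 1.8]{Buzzi}. This restriction is not smooth \cite{GJS}, and hyperfiniteness is known for special classes; see \cite{ST,FiniteRank}. We exclude the second alternative.

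\begin{theorem}\label{thm:subshifts}
Let $\Gamma$ be a countably infinite group whose finitely generated subgroups have subexponential growth, for instance $\Z$. Conjugacy of minimal $\Gamma$-subshifts is not a universal countable Borel equivalence relation.
\end{theorem}

Thus minimality does lower the degree for subshifts, although it does not for Cantor systems.

\subsection{Proof strategy}

The constructions in \cite{D1,D2} use free actions of finite groups. These are unavailable in some classes. In a uniquely ergodic system, an automorphism of order $k>1$ has a clopen fundamental domain of measure $1/k$, and no such set exists in the class of a Sturmian subshift. For Theorem~\ref{thm:soe} we keep the overall scheme of \cite{D1}: a countable family of subshifts with known factor maps, and inverse limits along Fra\"iss\'e sequences \cite{IS,Kubis}. We index the family by a freely generated category with no nontrivial automorphisms. This category carries compatible integer weights of total mass one, which allow us to extend a given subshift without changing its dimension group. The weights also identify all the factor maps.

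For Theorem~\ref{thm:groups} we use a device of \cite{D2}. There a continuum is inserted as a fibre over a minimal $\Z$-system with an action of a product of finite symmetric groups, and is recovered as a connected component. Zero-dimensional fibres need two new steps: an exact counting lemma, and a rigidity lemma that makes conjugacies preserve fibres. We also need the symmetric base over an arbitrary group, with control of its measures. Minimal flows with prescribed compact groups of automorphisms were first obtained for all countable groups in \cite{GTWZ}. Our use of the local lemma follows an idea of Bernshteyn \cite{Bernshteyn}.

Sections~\ref{sec:finite}--\ref{sec:recovery} prove Theorem~\ref{thm:soe}, Section~\ref{sec:groups} proves Theorem~\ref{thm:groups}, and Section~\ref{sec:subshifts} proves Theorem~\ref{thm:subshifts}.

\section{Parameters and independent choices}

\subsection{Coding and dimension groups}

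Actions of $\Gamma$ on $C$ form a closed subset of $\Homeo(C)^\Gamma$. Conjugacy and flip conjugacy are orbit relations of $\Homeo(C)$ and $\Homeo(C)\times\Z/2\Z$, which are isomorphic to closed subgroups of $S_\infty$. Both therefore reduce to graph isomorphism \cite{BK}, and only lower bounds are at issue. Our Cantor flows will come with enumerations of their clopen algebras for which equality, the Boolean operations and the action are Borel in the parameter. A back-and-forth construction with least indices then identifies each of them with an action on $C$ in a Borel way.

The \emph{dimension group} $K^0(Y)$ of a Cantor minimal system $(Y,T)$ is $C(Y,\Z)$ modulo the coboundaries $\phi\circ T-\phi$. Its order is induced by the nonnegative functions, and its unit is $[1]$.

\begin{proposition}\label{ext:k0}
For Cantor minimal systems the following hold.
\begin{enumerate}[label=(\roman*)]
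\item Strong orbit equivalence is equivalent to isomorphism of the unital ordered groups $K^0$ \cite[Theorem 2.1]{GPS}.
\item A factor map $Y\to Z$ induces an order embedding $K^0(Z)\to K^0(Y)$ \cite[Proposition 3.1]{GW}.
\item Every strong orbit equivalence class contains a minimal subshift of any prescribed finite entropy \cite{Sugisaki}.
\end{enumerate}
\end{proposition}

\subsection{Minimal subshifts contain no cubes}

The shift on $A^\Gamma$ is $(\delta y)(\gamma)=y(\gamma\delta)$. Let $A$ be finite and let $D,Q\subseteq\Gamma$ be finite and nonempty. A family $(y^\epsilon)_{\epsilon\in2^S}$ in $A^\Gamma$, where $S\subseteq\Gamma$, is a \emph{$(D,Q)$-cube} if:
\begin{enumerate}[label=(\alph*)]
\item $QS=\Gamma$, and the sets $Ds$, $s\in S$, are pairwise disjoint;
\item outside $DS$, the point $y^\epsilon$ does not depend on $\epsilon$;
\item $y^\epsilon|_{Ds}$ depends only on $\epsilon(s)$ and takes two distinct values.
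\end{enumerate}

\begin{lemma}\label{lem:cube}
For a minimal subshift $M\subseteq A^\Gamma$ and $D,Q$ as above, there is a finite $F\subseteq\Gamma$ such that every $(D,Q)$-cube has a member whose restriction to $F$ does not occur in $M$.
\end{lemma}
\begin{proof}
Put $E_0=DQ^{-1}$. For any cube, every right translate of $E_0$ contains some $Ds$. Choose $N$ with $e\,2^{-N}(|D||E_0|N)^2\le1$, and let $E$ be a union of $N$ disjoint right translates of $E_0$. Fix a pattern $w$ on $E$ occurring in $M$. By minimality there is a finite $P\subseteq\Gamma$ such that each $y\in M$ satisfies $(\gamma y)|_E=w$ for some $\gamma\in P$. Put $F=EP$.

Choose $\epsilon$ uniformly at random. The event $(\gamma y^\epsilon)|_E=w$ has probability at most $2^{-N}$, since $E\gamma$ contains $N$ of the sets $Ds$. It depends only on the bits indexed by $D^{-1}E\gamma$. It therefore shares bits with at most $(|D||E_0|N)^2$ such events, itself included. By the symmetric Lov\'asz local lemma \cite[Chapter 5]{AS}, some $\epsilon$ avoids these events for all $\gamma\in P$. Then $y^\epsilon|_F$ does not occur in $M$.
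\end{proof}

\section{Free amalgams and finite state sets}\label{sec:finite}

\subsection{The indexing category}

We construct a category $\cC$ with object set $\N$, and a contravariant functor $\g$ from $\cC$ to finite graphs and induced embeddings. Let $\g(0)$ be empty. Each object $d\ge1$ is created from a \emph{request}. This consists of arrows $f_i:b_i\to a$ $(i=0,1)$ between earlier objects, a finite graph $\g(d)$, and embeddings $\g(b_i)\to\g(d)$ that agree on $\g(a)$. We adjoin arrows $\pi_i:d\to b_i$, subject only to
\[
 f_0\pi_0=f_1\pi_1,
\]
and let $\g(\pi_i)$ be the given embeddings. This does not change the arrows between earlier objects. Every nonidentity arrow from $d$ factors through $\pi_0$ or $\pi_1$, and every object has an arrow to $0$. By dovetailing, we arrange that every request is eventually used, up to isomorphism of its graph. When an object $d\ge1$ is under discussion, $a,b_i,f_i,\pi_i$ refer to its request.

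Two inverse sequences in $\cC$ are \emph{intertwined} if, after passing to subsequences, they are joined by a zigzag of arrows whose two-step composites are the bonding arrows.

\begin{lemma}\label{lem:generic}
To each graph $G$ on $\N$ we can assign, in a Borel way, an inverse sequence $(d_j^G)_j$ in $\cC$ such that $G\cong G'$ if and only if the two sequences are intertwined. The direct limit of the graphs $\g(d_j^G)$ is $G$.
\end{lemma}
\begin{proof}
Let $\cC_G$ have as objects the pairs $(d,e)$, where $e:\g(d)\to G$ is an embedding. Its arrows are the arrows of $\cC$ that respect the embeddings. Any two arrows with a common target can be completed to a commutative square: use the request whose graph is induced by $G$ on the union of the two images.

Starting from $u_0=(0,\varnothing)$, we build $u_0\leftarrow u_1\leftarrow\cdots$ in $\cC_G$ with the following property. For every $f:v\to u_i$ there are $j>i$ and $f':u_j\to v$ such that $ff'$ is the bonding arrow. To do so, visit each code for a pair $(i,f)$ infinitely often. When the code is valid, amalgamate $f$ with the bonding arrow from the last term, and take the new corner as the next term. Choosing least codes makes this Borel. Let $d_j^G$ be the object underlying $u_j$.

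Every object of $\cC_G$ maps to $u_0$, and so receives an arrow from some $u_j$. Since every vertex is covered by some object, the direct limit is $G$. Applying $\g$ to a zigzag therefore gives an isomorphism of graphs. Conversely, an isomorphism identifies $\cC_G$ with $\cC_{G'}$ over $\cC$. Start from the identity of $u_0$ and apply the property above to the two sequences in turn. This gives a zigzag.
\end{proof}

\subsection{States and weights}

For each $n$ we define a functor $d\mapsto S_d^n$ from the objects $0,\ldots,n$ to nonempty finite sets, with $S_0^n$ a point. We use the same letter for an arrow and the map it induces. The following conditions will hold.
\begin{enumerate}[label=(S\arabic*)]
\item Every arrow induces a surjection.
\item For $d\ge1$, the fibres of $\pi_0$ and $\pi_1$ in $S_d^n$ generate the equivalence relation whose classes are the fibres of $f_0\pi_0$. The map $(\pi_0,\pi_1)$ is not injective.
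\item There are strictly positive rational probability vectors on the sets $S_d^n$ that are preserved by all arrows.
\end{enumerate}
A \emph{weight} at level $n$ is a family $(w_d)_{d\le n}$ of formal integer combinations $w_d\in\Z S_d^n$ that is preserved by all arrows. All its members have the same total mass.

\begin{lemma}\label{lem:extend}
Under \textup{(S1)} and \textup{(S2)}, a compatible family $(w_d)_{d\le k}$ with $k\le n$ extends to a weight.
\end{lemma}
\begin{proof}
To extend to the next object $d$, regard $S_d^n$ as the edge set of a bipartite multigraph on $S_{b_0}^n\sqcup S_{b_1}^n$. Its components correspond to the points of $S_a^n$. By compatibility, the two sides of each component have equal total weight. Removing leaves from a spanning tree one at a time gives integer edge weights with the required sums at all vertices.
\end{proof}

Suppose level $n$ is defined. There is a weight of mass one by Lemma~\ref{lem:extend}, and a strictly positive weight by (S3). Adding a large multiple of the latter to generators of the group of weights, and keeping that multiple too, we obtain generators $w^1,\ldots,w^r$ with all coefficients at least two. Their masses have greatest common divisor one. Let $I=I_1\sqcup\cdots\sqcup I_r$, where $|I_j|$ is the mass of $w^j$, and put $H=\prod_j\Sym(I_j)$. These data depend on $n$. For $d\le n$ define
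\begin{equation}\label{eq:states}
 S_d^{n+1}=\Bigl\{x:I\to S_d^n\ :\ \sum_{i\in I_j}[x(i)]=w_d^j\ \text{ for all }j\Bigr\}.
\end{equation}
Arrows act by composition. The group $H$ acts transitively on each of these sets and commutes with the arrows. This gives (S1), and (S3) holds with the uniform measures.

To check (S2), fix $x\in S_d^{n+1}$ and let $H_i$ be the stabilizer of $\pi_ix$. The class of $x$ under the generated relation is $\langle H_0,H_1\rangle x$. The group $H_i$ contains each transposition within an $I_j$ whose two letters have the same image under $\pi_i$. Since $x(I_j)=S_d^n$, condition (S2) at level $n$ shows that these transpositions generate the stabilizer of $f_0\pi_0x$. This proves the first assertion. For the second, every $x$ is moved by a transposition that fixes both $\pi_0x$ and $\pi_1x$.

For the new object $d=n+1$, put
\[
 S_d^{n+1}=\bigl(S_{b_0}^{n+1}\times_{S_a^{n+1}}S_{b_1}^{n+1}\bigr)\times\{0,1\}.
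\]
Conditions (S1) and (S2) are immediate. For (S3), use the relatively independent measure and a fair coin.

\subsection{Tables are arrows}

A \emph{table} from $d$ to $b$ is a sequence of maps $\psi_n:S_d^n\to S_b^n$, defined for large $n$, such that $\psi_{n+1}(x)=\psi_n\circ x$. We identify tables that eventually agree. Every arrow induces a table.

\begin{proposition}\label{prop:tables}
Every table is induced by a unique arrow.
\end{proposition}
\begin{proof}
By \eqref{eq:states}, $\psi_n$ sends $w_d^j$ to $w_b^j$ for each $j$. Hence it sends $w_d$ to $w_b$ for every weight $w$ at level $n$. Lemma~\ref{lem:extend} also gives the following fact for an object $c\ge1$:
\begin{quote}
$(\dagger)$ if $v\in\Z S_c^n$ is annihilated by both projections of $c$, some weight equals $v$ at $c$ and vanishes at all earlier objects.
\end{quote}
We prove existence by induction on $d$, working at a large level $n$.

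The case $b>d$ is impossible. Indeed, (S2) and $(\dagger)$ would give a weight with $w_d=0$ and $w_b\ne0$.

Suppose $b=d\ge1$. For $x\in S_d^{n+1}$, choose $g\in H$ moving $x$ and fixing both of its projections. By $(\dagger)$, $\psi_{n+1}$ fixes $[x]-[gx]$. Thus $\psi_{n+1}x=x$, and the table is the identity. The case $b=d=0$ is trivial.

Suppose $b<d$ and that $\psi_n$ factors through neither $\pi_0$ nor $\pi_1$. Fix $x\in S_d^{n+1}$ and put $y=\psi_{n+1}x$. Every letter occurs at least twice in $x|_{I_1}$. So there are disjoint transpositions $g_0,g_1\in H$ such that $g_i$ fixes $\pi_ix$ and moves $y$. Both projections annihilate
\[
 v=[x]-[g_0x]-[g_1x]+[g_0g_1x].
\]
By $(\dagger)$, its image $[y]-[g_0y]-[g_1y]+[g_0g_1y]$ is zero. But $[y]$ has a positive coefficient in this sum, a contradiction. Hence $\psi_n$ factors through some $\pi_i$. By (S1), the whole table is then $\chi\pi_i$ for a table $\chi$ from $b_i$ to $b$, and the induction applies.

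For uniqueness, let $f,f':d\to b$ induce the same table, and again induct on $d$. If $b=d$, both are the identity. If both factor through the same $\pi_i$, cancel it by (S1). Otherwise we may write $f=k_0\pi_0$ and $f'=k_1\pi_1$. By (S2), the common table factors through $f_0\pi_0$. The resulting table from $a$ to $b$ is induced by an arrow $k$. By (S1) and induction, $k_i=kf_i$. Thus $f=kf_0\pi_0=kf_1\pi_1=f'$.
\end{proof}

\section{Extensions with the same dimension group}\label{sec:symbolic}

\subsection{Blocks and templates}

Fix an infinite minimal subshift $(Z,T)$ over $\Z$. A homeomorphism $\alpha$ of $Z$ with $\alpha T=T^{\pm1}\alpha$ is given by a finite local rule. We can therefore list those that are not powers of $T$ as $\alpha_0,\alpha_1,\ldots$; the list may be finite or empty.

Choose $z_0\in Z$ whose orbit contains no $\alpha_jz_0$. For the $\alpha_j$ that commute with $T$, this is automatic by minimality. If $\alpha_j$ reverses time, the fixed set of $T^k\alpha_j$ meets each orbit at most once and so is nowhere dense. Baire's theorem gives $z_0$.

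We shall choose $0=R_0<R_1<\cdots$. An \emph{$n$-mark} of $z\in Z$ is a time $p$ such that $T^pz$ agrees with $z_0$ on $[-R_n,R_n]$. An \emph{$n$-block} is an interval $[p,p')$ between consecutive $n$-marks. Its \emph{type} is the word $z|_{[p-R_n,p'+R_n]}$. There are finitely many types. Let $\lambda_n$ and $\Lambda_n$ be the least and greatest block lengths. Since $Z$ is aperiodic, $\lambda_n$ is large when $R_n$ is large.

Given $R_n$, put $C_n=4\Lambda_n+R_n$. By minimality there is a finite $Q_n\subseteq\Z$ with the following property. In every $z\in Z$, each word of $Z$ of length $2C_n+1$ occurs at a set $S$ of centres that are more than $2C_n$ apart and satisfy $Q_n+S=\Z$. Apply Lemma~\ref{lem:cube} with $D=[-2\Lambda_n,2\Lambda_n]$ and $Q_n$, both to $Z$ and to its mirror image. Choose $F_n\ge2C_n$ so that $[-F_n+\Lambda_n,F_n-\Lambda_n]$ contains the two resulting sets.

Let $I,H$ be the level-$n$ data in \eqref{eq:states}, and fix $i_0\in I$. A \emph{template} for a type of $(n+1)$-block $[p,p')$ assigns an entry in $I\cup\{\star\}$ to each $n$-mark in the block. Let $\tau^-,\tau^+$ be the types of the $n$-blocks of $z_0$ that end and begin at $0$.

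\begin{lemma}\label{lem:templates}
There are $D_n\ge3\Lambda_n$ and $m\in\N$ such that, for all sufficiently large $R_{n+1}$, the templates can be chosen as follows.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item Within distance $D_n$ of either end, all templates have the same entries, and these include every index. The entry at $p$ is $i_0$. All stars lie in $[p'-D_n,p')$, and $p'-p>3D_n$.
\item For each $z\in Z$ and each assignment of indices to its $n$-marks in $[-F_n-\Lambda_n,F_n+\Lambda_n]$, every template contains a copy of this assignment. It lies over a copy of the word of $z$ on that interval enlarged by $R_n$.
\item There are $m$ stars, no two consecutive and none in the last position. Each star, like $p'$, separates a block of type $\tau^-$ from one of type $\tau^+$. The $m+1$ entries that precede the stars and $p'$ form an $H$-invariant multiset. So do the $m$ entries that follow the stars.
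\item If stars are read as $i_0$, then for each $n$-type the entries at the left ends of blocks of that type form an $H$-invariant multiset.
\end{enumerate}
\end{lemma}
\begin{proof}
A multiset is $H$-invariant when its multiplicity is constant on each $I_j$. The numbers $|I_j|$ have greatest common divisor one. Hence every large integer is the size of such a multiset, with all multiplicities as large as desired. Choose $m$ so that $m$ and $m+1$ are such sizes.

Conditions (T1)--(T3) ask for finitely many patterns. By minimality we can place them disjointly on the $n$-marks of $z_0$. Use nonnegative times for the beginning of a block, including the patterns in (T2), and negative times for its end. Choose $D_n$ so that $[-D_n,D_n]$ contains all these marks, and give the other marks in this interval arbitrary indices. If $R_{n+1}$ is large, every $(n+1)$-block agrees with $z_0$ around both ends and contains each $n$-type as often as we wish. Copy the prescribed entries. Their number does not depend on $R_{n+1}$, so the remaining entries can be filled in to satisfy (T4).
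\end{proof}

Take $R_{n+1}$ so large that, in addition,
\begin{equation}\label{eq:scale}
\begin{gathered}
 \lambda_{n+1}\ge(n+1)\max_{d\le n+1}\log|S_d^{n+1}|,\\
 \alpha_jz_0\text{ has no $(n+1)$-mark in }[-4D_n,4D_n]\qquad(j\le n).
\end{gathered}
\end{equation}

\subsection{The subshifts}

For $n\ge d$, let $X_d^n$ consist of the points $z\in Z$ together with an arbitrary \emph{$n$-state} in $S_d^n$ at each $n$-mark. This is a subshift. Define a map $X_d^{n+1}\to X_d^n$ as follows. If an $(n+1)$-block has states $x$ and $x^+$ at its left and right ends, give a mark with entry $i$ the state $x(i)$, and give a star the state $x^+(i_0)$. By (T1), this map is an equivariant embedding. We regard it as an inclusion and put
\[
 X_d=\bigcap_{n\ge d}X_d^n\subseteq X_d^d.
\]
The \emph{symbols} of a point are its coordinates in $X_d^d$. We use two properties repeatedly.
\begin{itemize}
\item[(L)] Given the type of an $n$-block, its symbols are determined by the $n$-states at its two ends. Conversely, its symbols determine the $n$-state at its left end.
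\item[(P)] The pattern of symbols and $n$-states shown by a point of $X_d^n$ on $[-F_n,F_n]$ occurs in every point of $X_d$.
\end{itemize}
Property (L) follows from (T1) by induction. Property (P) follows from (L) and (T2), because each $x\in S_d^{n+1}$ maps $I$ onto $S_d^n$. In particular, $X_d$ is minimal.

An arrow $d\to b$, applied at each mark, commutes with the inclusions. It therefore induces a factor map $X_d\to X_b$ over $Z=X_0$. This defines a functor on $\cC$.

\begin{proposition}\label{prop:k0}
The map $K^0(Z)\to K^0(X_d)$ is onto, and $\htop(X_d)=\htop(Z)$.
\end{proposition}
\begin{proof}
We have $\htop(Z)\le\htop(X_d^n)\le\htop(Z)+\lambda_n^{-1}\log|S_d^n|$, and likewise $\htop(Z)\le\htop(X_d)\le\htop(X_d^n)$. So the entropy assertion follows from \eqref{eq:scale}.

Let $\phi\in C(X_d,\Z)$. For every $n$, it is cohomologous to the function supported on $n$-marks that records its sum over the following block. After a shift, we may assume that $\phi$ depends on the symbols in $[0,r]$. Take $n>d$ with $\lambda_{n-1}>r$. The sum over an $n$-block $[p,p')$ involves only this block and the first $(n-1)$-block after $p'$. By (T1), the states at both ends of the latter are determined by the $n$-state at $p'$. By (L), the sum is therefore a function $\phi_1(\tau,s,s^+)$ of the type and the two end states of $[p,p')$.

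Now sum $\phi_1$ over an $(n+1)$-block of type $\tau'$ with end states $x,x^+$. Put $v=x^+(i_0)$. By (T3), the terms involving $v$ add up to
\[
 \sum_{i\in J^-}\phi_1(\tau^-,x(i),v)+\sum_{i\in J^+}\phi_1(\tau^+,v,x(i)),
\]
where $J^\pm$ are fixed $H$-invariant multisets. By \eqref{eq:states}, this does not depend on $x$. The whole sum thus has the form $A(\tau',x)+A'(x^+)$. It is cohomologous to $\phi_2(\tau',x)=A(\tau',x)+A'(x)$.

Finally, sum $\phi_2$ over an $(n+2)$-block of type $\tau''$ with end states $y,y^+$. Here $m,\tau^+,i_0$ denote the data of level $n+1$. By (T4) and \eqref{eq:states}, the result is
\[
 c(\tau'')+m\,\phi_2(\tau^+,y^+(i_0))-m\,\phi_2(\tau^+,y(i_0))
\]
for some function $c$. The last two terms form a coboundary, and $c(\tau'')$ depends only on $z$.
\end{proof}

\section{Recovering the graph}\label{sec:recovery}

Let $\Phi$ be a continuous map from $X_d$ to a subshift, with $\Phi T=T^{\pm1}\Phi$. For some $r$, a fixed rule computes $\Phi(y)(p)$ from the symbols of $y$ within distance $r$ of $\pm p$. Below, $n$ is always large enough that $\lambda_n>r$. By (P), the rule then extends $\Phi$ to $X_d^n$.

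\begin{lemma}\label{lem:descent}
If $\Phi$ takes values in $Z$, it factors through the projection $X_d\to Z$.
\end{lemma}
\begin{proof}
Replacing the target by its mirror image if necessary, assume $\Phi T=T\Phi$. By (L), changing the $n$-state at a mark $p$ affects the image only within $2\Lambda_n$ of $p$. The image on that interval is determined by $z$ on $[p-C_n,p+C_n]$ and the $n$-states within $4\Lambda_n$ of $p$.

Suppose that some such change alters the image. The word $z|_{[p-C_n,p+C_n]}$ recurs at a set $S$ of centres as in the definition of $Q_n$. Copy the surrounding states to each centre, and choose independently between the two central states. The images form a $([-2\Lambda_n,2\Lambda_n],Q_n)$-cube. By the choice of $F_n$, one of them shows a forbidden word in $[-F_n+\Lambda_n,F_n-\Lambda_n]$. This contradicts (P). So no single change alters the image, and by continuity the image depends only on $z$.
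\end{proof}

\begin{lemma}\label{lem:align}
If $b\ge1$ and $\Phi$ maps $X_d$ onto $X_b$ and covers a homeomorphism $\alpha$ of $Z$, then $\alpha$ is a power of $T$.
\end{lemma}
\begin{proof}
Otherwise $\alpha=\alpha_j$ for some $j$. Take $n\ge j$ large. By (L), membership in $X_b^{n+1}$ over a given point of $Z$ can be tested on pairs of consecutive $(n+1)$-blocks. Hence (P) shows that the extension of $\Phi$ maps $X_d^{n+1}$ into $X_b^{n+1}$ and covers $\alpha$.

Let $[q,q')$ be the $(n+1)$-block of $\alpha z_0$ containing $0$. By \eqref{eq:scale}, $q<-4D_n$ and $q'>4D_n$. For $y\in X_d^{n+1}$ over $z_0$, let $\theta(y)$ be the $(n+1)$-state of $\Phi(y)$ at $q$. By (T1), it can be read from the $n$-states near either end of $[q,q')$. By (L), it is therefore determined by the $n$-states of $y$ within $2D_n$ of $\pm q$, and also by those within $2D_n$ of $\pm q'$.

One of these windows lies to the left of $-D_n$. By (T1), its states depend only on the $(n+1)$-states at negative marks. The other lies to the right of $0$, and its states depend only on the $(n+1)$-states at nonnegative marks. These two families can be varied independently in $X_d^{n+1}$. Thus $\theta$ is constant.

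On the other hand, $\Phi$ maps the fibre of $X_d$ over $z_0$ onto the fibre of $X_b$ over $\alpha z_0$. In the latter fibre, every state occurs at $q$. Indeed, the $k$-state at a given $k$-mark has the form $x(i)$, where $x$ is the $(k+1)$-state at some mark, and $x(i)$ takes all values as $x$ varies. Induction and compactness give the claim. Since $|S_b^{n+1}|\ge2$ by (S2), we have a contradiction.
\end{proof}

\begin{lemma}\label{lem:arrow}
Every factor map $\Phi:X_d\to X_b$ over $Z$ is induced by a unique arrow.
\end{lemma}
\begin{proof}
By (L), for large $n$ the $n$-state of $\Phi(y)$ at a mark is a function $\theta$ of the types of three consecutive $n$-blocks and the four states at their ends. The given mark is the second of the four. Consider an $(n+1)$-block on which $y\in X_d$ has state $x$ and $\Phi(y)$ has state $x'$. By (T2),
\[
 \theta\bigl(\beta;x(i_1),x(i_2),x(i_3),x(i_4)\bigr)=x'(i_2)
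\]
for all indices $i_1,\ldots,i_4$ and every triple $\beta$ of consecutive types in $Z$. Since $x$ is onto, $\theta$ is a function $\psi_n$ of its second state alone, and $x'=\psi_n\circ x$. By (P), every state occurs in $X_d$. Hence $(\psi_n)$ is a table and is determined by $\Phi$. Apply Proposition~\ref{prop:tables}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:soe}]
By Proposition~\ref{ext:k0}(iii), choose a minimal subshift $Z$ of entropy $t$ in the given class. With the sequences of Lemma~\ref{lem:generic}, put
\[
 Y_G=\varprojlim_jX_{d_j^G}.
\]
This system is minimal, infinite and zero-dimensional, so it is a Cantor minimal system. Its clopen algebra is a direct limit that is Borel in $G$. Every integer-valued continuous function on $Y_G$ comes from a finite stage. Propositions~\ref{prop:k0} and~\ref{ext:k0} therefore show that $Y_G$ has entropy $t$ and is strongly orbit equivalent to $Z$. If $G\cong G'$, a zigzag from Lemma~\ref{lem:generic} gives a conjugacy $Y_G\to Y_{G'}$.

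Conversely, let $h:Y_G\to Y_{G'}$ be a homeomorphism with $hT=T^{\pm1}h$. Its composite with the projection to any stage factors through a stage of $Y_G$, because the symbol at time zero does. The same holds for $h^{-1}$. By Lemma~\ref{lem:descent}, $h$ covers a homeomorphism of $Z$. By Lemma~\ref{lem:align}, this homeomorphism is a power of $T$. So $h$ is a conjugacy, and after composing with a shift we may assume that it covers the identity.

Factoring $h$ and $h^{-1}$ alternately through later and later stages gives a zigzag of factor maps over $Z$. Its two-step composites are the bonding maps. By Lemma~\ref{lem:arrow}, it comes from a zigzag in $\cC$ with the same property. Lemma~\ref{lem:generic} gives $G\cong G'$. Thus $G\mapsto Y_G$ is a reduction both to conjugacy and to flip conjugacy.
\end{proof}

\section{Actions of countable groups}\label{sec:groups}

Let $\Gamma$ and $Z$ be as in Theorem~\ref{thm:groups}. Write $\Gamma$ as an increasing union of finite symmetric sets $\Gamma_n\ni1$. Let $\Omega=\bigsqcup_n\Omega_n$ with $|\Omega_n|=4^n$, and put $K=\prod_n\Sym(\Omega_n)$. Fix a decreasing neighbourhood basis $(N_n)$ of open normal subgroups of $K$.

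A \emph{clopen tower} $(S,V)$ consists of a finite $S\subseteq\Gamma$ and a clopen $V\subseteq Z$ whose translates $sV$, $s\in S$, are disjoint. Its \emph{columns} are the sets $Sz$, $z\in V$. We use two known results.

\begin{proposition}\label{ext:groups}
\textup{(i)} Homeomorphism of nonempty closed subsets of $C$ is Borel complete \cite{CG}.

\textup{(ii)} Let $\Gamma$ be amenable, $W\subseteq\Gamma$ finite, and $\delta>0$. There are finitely many disjoint clopen towers $(S,V)$ in $Z$, each satisfying $|\{s\in S:Ws\subseteq S\}|\ge(1-\delta)|S|$, whose union has measure at least $1-\delta$ for every invariant probability measure \cite[Theorem 3.13 and its proof]{KS}.
\end{proposition}

\subsection{A compact extension}

\begin{proposition}\label{prop:skew}
There are a minimal Cantor extension $B$ of $Z$ and a continuous cocycle $c:\Gamma\times B\to K$ such that $X=B\times K$, with $\gamma(b,k)=(\gamma b,c(\gamma,b)k)$, is minimal. If $\Gamma$ is amenable, we can arrange that $X\to Z$ is bijective on invariant probability measures and preserves their entropies.
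\end{proposition}
\begin{proof}
Call an equivalence relation on $Z$ \emph{elementary} if its classes are the columns of a partition into finitely many clopen towers. Given such a relation and disjoint clopen towers, we may merge, inside each column of the towers, all classes contained in that column. The result is again elementary.

Fix $z_*\in Z$ and refining clopen partitions $\mathcal P_n$ that generate the topology. We construct increasing elementary relations $E_n$ and locally constant maps $u_n:Z\to K$. Start with equality and $u_0=1$. The \emph{profile} of an $E_n$-class counts its points $z\in U$ with $u_n(z)\in\kappa$, for each $U\in\mathcal P_n$ and $\kappa\in K/N_n$. Only finitely many profiles occur.

Given any elementary $E_{n+1}\supseteq E_n$, define $v:Z\to K$ to be constant on $E_n$-classes as follows. Inside each $E_{n+1}$-class, let $v$ run cyclically through coset representatives of $N_n$ on the $E_n$-classes of each profile. After subdividing the towers, this can be done with $v$ locally constant. Put $u_{n+1}=u_nv$. A complete cycle contributes equally to all cosets. So there is a constant $M_n$, independent of $E_{n+1}$, such that every $E_{n+1}$-class $O$ satisfies
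\begin{equation}\label{eq:discrepancy}
 \sum_{U\in\mathcal P_n}\sum_{\kappa\in K/N_n}
 \Bigl||O\cap U\cap u_{n+1}^{-1}(\kappa)|-\frac{|O\cap U|}{[K:N_n]}\Bigr|\le M_n.
\end{equation}

We now choose $E_{n+1}$. If $\Gamma$ is amenable, take a finite $\Gamma'\supseteq\Gamma_n$ with $|\Gamma'|>nM_n$, and a finite $W$ such that the $E_n$-class of each $z$ lies in $Wz$. Merge along towers given by Proposition~\ref{ext:groups}(ii) for $W\Gamma'$ and a small $\delta$. Then the class of $z$ contains $\Gamma'z$, outside a set of measure less than $2^{-n}$ for every invariant measure. In all cases, next merge along one thin tower whose base contains $z_*$. Choose it so that the class of $z_*$ contains $\Gamma_nz_*$ and more than $M_n[K:N_n]$ points of the $\mathcal P_n$-cell of $z_*$.

If $\gamma z\mathrel{E_n}z$, put $c(\gamma,z)=u_n(\gamma z)u_n(z)^{-1}$. This value does not depend on $n$, and it is locally constant on an open set of points $z$. Let $Z_0$ be the invariant set on which it is defined for all $\gamma$. Then $z_*\in Z_0$. In the amenable case, $Z_0$ is conull for every invariant measure. Let $B$ be the closure of $\{(z,(c(\gamma,z))_\gamma):z\in Z_0\}$ in $Z\times K^\Gamma$. The cocycle identity extends the action and $c$ continuously to $B$. Each point of $Z_0$ has a single preimage, and these preimages are dense. Hence $B$ is a minimal Cantor flow.

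Let $b_*$ lie over $z_*$. By \eqref{eq:discrepancy}, $c(\gamma,z_*)$ meets every coset of $N_n$ while $\gamma z_*$ stays in the $\mathcal P_n$-cell of $z_*$. So the orbit closure of each $(b_*,k)$ contains $\{b_*\}\times K$, and hence all of $X$. Every subflow projects onto $B$ and so contains such a point. Thus $X$ is minimal.

Let $\Gamma$ be amenable, and let $\nu$ be an invariant measure on $X$ with image $\mu$ on $Z$. View $\nu$ as a measure on $Z_0\times K$. Fix $U\in\mathcal P_j$ and $\kappa\in K/N_j$, and let $n\ge j$. By invariance, $\nu(U\times\kappa)$ is the average proportion of the lifted class
\[
 \{(z',u_{n+1}(z')u_{n+1}(z)^{-1}k):z'\mathrel{E_{n+1}}z\}
\]
that lies in $U\times\kappa$. By \eqref{eq:discrepancy}, this average is within $1/n+2^{-n}$ of $\mu(U)/[K:N_j]$. So $\nu$ is the product of $\mu$ and Haar measure. Conversely, this product is invariant. It is an inverse limit of finite extensions of $\mu$, so the entropy addition formula \cite{WZ} shows that it has the same entropy as $\mu$.
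\end{proof}

\subsection{Inserting a fibre}

Fix $b_0\in B$ and put $\Sigma=\{b_0\}\times K$. Its translates are pairwise disjoint, since $B$ is free. We shall choose clopen sets $B=V_0\supsetneq V_1\supsetneq\cdots$ with intersection $\{b_0\}$, and a locally constant map $a:B\setminus\{b_0\}\to\Omega$ that sends $V_n\setminus V_{n+1}$ into $\Omega_n$. Define
\[
 \xi:X\setminus\Sigma\to\Omega,\qquad\xi(b,k)=k^{-1}a(b).
\]

Let $P=2^{\le\N}$ be the compact zero-dimensional space of finite and infinite binary strings, in which the finite strings are isolated. Let $J\subseteq P$ be compact, and let $\ell:\Omega\to J$ satisfy $\ell(\Omega_n)\to J$ in the Hausdorff metric. Put
\[
 Y_\ell=\{(x,y)\in X\times J^\Gamma:y(\gamma)=\ell\xi(\gamma x)\text{ whenever }\gamma x\notin\Sigma\}.
\]
This is a free flow. Its fibres over $\Gamma\Sigma$ are homeomorphic to $J$, and its other fibres are points. The next lemma adapts the graph-closure construction of \cite{D2}.

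\begin{lemma}\label{lem:insert}
The flow $Y_\ell$ is a minimal Cantor flow. It is conjugate to $Y_{\ell'}$ whenever there are a homeomorphism $h:J\to J'$ and $g\in K$ such that
\begin{equation}\label{eq:match}
 \max_{\omega\in\Omega_n}d\bigl(h\ell(\omega),\ell'(g\omega)\bigr)\longrightarrow0.
\end{equation}
\end{lemma}
\begin{proof}
Consider a point $((b_0,k),y)$. Choose $\omega_n\in\Omega_n$ with $\ell\omega_n\to y(1)$, and $b_n\in V_n\setminus V_{n+1}$ outside $\Gamma b_0$. Change only the $n$th coordinate of $k$ to obtain $k^n$ with $\xi(b_n,k^n)=\omega_n$. The unique points over $(b_n,k^n)$ converge to the given point. So the one-point fibres are dense. Every subflow projects onto $X$ and hence contains them, which proves minimality. An infinite minimal zero-dimensional flow is a Cantor flow.

The automorphism $x=(b,k)\mapsto x'=(b,kg^{-1})$ of $X$ preserves $\Sigma$ and satisfies $\xi(x')=g\xi(x)$. Lift it by putting $y'(\gamma)=\ell'\xi(\gamma x')$ if $\gamma x\notin\Sigma$, and $y'(\gamma)=h(y(\gamma))$ otherwise. This is an equivariant bijection. Each coordinate $y'(\gamma)$ is continuous where $\gamma x\notin\Sigma$, and \eqref{eq:match} gives continuity where $\gamma x\in\Sigma$.
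\end{proof}

For each clopen $U\subseteq X$, the map $x\mapsto(1_U(\gamma x))_\gamma$ sends $X$ onto a minimal subshift. List these subshifts as $\mathcal M_0,\mathcal M_1,\ldots$.

\begin{lemma}\label{lem:rigid}
The sets $V_n$ and the map $a$ can be chosen so that, for every $\ell$ and $j$, every equivariant continuous map $Y_\ell\to\mathcal M_j$ is constant on the fibres over $X$.
\end{lemma}
\begin{proof}
Fix $\bar x=(\bar b,1)$ with $\bar b\notin\Gamma b_0$. Suppose that $V_n$ and $a|_{B\setminus V_n}$ are defined. Choose a finite $Q_n$ with $Q_n(V_n\times\kappa)=X$ for all $\kappa\in K/N_n$. Let $F_n$ be the union of the sets given by Lemma~\ref{lem:cube} for $(\mathcal M_j,\Gamma_i,Q_n)$ with $i,j\le n$. Put $H_n=\Gamma_nF_n$.

For each $\theta:H_n\to\Omega_n$ choose $x_\theta=(b_\theta,1)$, with the points $b_\theta$ and $b_0$ in pairwise different orbits. Take $x_\theta$ so close to $\bar x$ that the following hold for $\gamma\in H_n$: the points $\gamma x_\theta$ and $\gamma\bar x$ are within $2^{-n}$; they lie both inside or both outside $V_n\times K$; and in the latter case they have the same value of $\xi$. In the former case, prescribe $a(\gamma b_\theta)$ so that $\xi(\gamma x_\theta)=\theta(\gamma)$. These are finitely many prescriptions at distinct points. Choose a clopen neighbourhood $V_{n+1}\subsetneq V_n$ of $b_0$, of diameter less than $2^{-n}$, that avoids them. Extend $a$ to a locally constant map $V_n\setminus V_{n+1}\to\Omega_n$.

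Now let $\Phi:Y_\ell\to\mathcal M_j$ be continuous and equivariant. Extend its coordinate at $1$ to a locally constant function $\phi$ on $X\times P^\Gamma$, and extend $\Phi$ equivariantly. There are $D=\Gamma_i$ and $\eta>0$ such that $\phi(x,y)$ is unchanged when $x$ and the coordinates $y|_D$ move by less than $\eta$, whatever the other coordinates do.

Suppose that $\Phi$ separates two points $(x^*,y^0)$ and $(x^*,y^1)$ of $Y_\ell$. After a translation, $x^*=(b_0,k^*)$. Then $y^0,y^1$ differ only at $1$, so their images differ somewhere in $D$. Take $n\ge i,j$ large, with $2^{-n}<\eta$, and put $W=V_n\times k^*N_n$. For all $x\in W$ we then have
\[
 \gamma x\notin V_n\times K,\quad\xi(\gamma x)=\xi(\gamma x^*)\quad(\gamma\in D^2\setminus\{1\}),
 \qquad d(\gamma x,\gamma x^*)<\eta\quad(\gamma\in D).
\]
There are also $\omega^0,\omega^1\in\Omega_n$ with $\ell\omega^0,\ell\omega^1$ within $\eta$ of $y^0(1),y^1(1)$, respectively.

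Let $S=\{s:s\bar x\in W\}$. Then $Q_nS=\Gamma$ and the sets $Ds$ are disjoint. For $\epsilon\in2^S$, define $\zeta^\epsilon(\gamma)$ to be $\xi(\gamma\bar x)$ if $\gamma\bar x\notin V_n\times K$, to be $\omega^{\epsilon(\gamma)}$ if $\gamma\in S$, and to be $\omega^0$ otherwise. Put $v^\epsilon=\Phi(\bar x,\ell\circ\zeta^\epsilon)$. The displayed conditions give
\[
 v^\epsilon(\delta s)=\Phi(x^*,y^{\epsilon(s)})(\delta)\qquad(\delta\in D,\ s\in S),
\]
and $v^\epsilon$ does not depend on $\epsilon$ outside $DS$. So $(v^\epsilon)$ is a $(D,Q_n)$-cube, and some $v^\epsilon|_{F_n}$ does not occur in $\mathcal M_j$. Choose $\theta$ to agree with $\zeta^\epsilon$ wherever $\gamma\bar x\in V_n\times K$. The point of $Y_\ell$ over $x_\theta$ has an image that agrees with $v^\epsilon$ on $F_n$. This is a contradiction.
\end{proof}

\subsection{Counting points in the fibre}

For zero-dimensional fibres, \eqref{eq:match} requires exact equality of counts in clopen sets. The next lemma supplies it.

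\begin{lemma}\label{lem:count}
To each nonempty closed $L\subseteq C$ we can assign a pair $(J_L,\ell_L)$ as above, with $J_L$ infinite and $\ell_L$ Borel in $L$, so that the following hold. If $J_L$ and $J_{L'}$ are homeomorphic, then so are $L$ and $L'$. If $L$ and $L'$ are homeomorphic, then \eqref{eq:match} holds for some $h$ and $g$.
\end{lemma}
\begin{proof}
Inserting zeros in alternate coordinates, we may assume that $L$ is null for the uniform measure $\beta$ on $C$. Let $\mathcal T$ be the set of finite strings that have an extension in $L$, and put $J_L=C\cup\mathcal T$. The isolated points of $J_L$ are those of $\mathcal T$, and they accumulate exactly on $L$. This proves the first assertion.

For $t\in\mathcal T$, let $r(t)$ be its leftmost extension in $L$. For clopen $U\subseteq J_L$ put
\[
 \beta(U)=\beta(U\cap C),\qquad m(U)=\sum_{t\in\mathcal T}\bigl(1_U(t)-1_U(r(t))\bigr).
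\]
The sum has finitely many nonzero terms, and $m$ is finitely additive. To define $\ell_L$ on $\Omega_n$, first send $2^n$ elements to $s0^\infty$ for each string $s$ of length $n$. Then, for each $t\in\mathcal T$ of length less than $n$, redirect one element from $(r(t)|_n)0^\infty$ to $t$. Each point loses at most $n<2^n$ elements. Making least choices, we obtain a Borel assignment with $\ell_L(\Omega_n)\to J_L$. For each clopen $U$ and all large $n$,
\begin{equation}\label{eq:count}
 |\Omega_n\cap\ell_L^{-1}(U)|=4^n\beta(U)+m(U).
\end{equation}

Let $h_0:L\to L'$ be a homeomorphism. For clopen sets $U\subseteq J_L$ and $U'\subseteq J_{L'}$, write $U\sim U'$ if $h_0(U\cap L)=U'\cap L'$, $\beta(U)=\beta(U')$ and $m(U)=m(U')$. The whole spaces are related. If $U$ misses $L$, it consists of a clopen subset of $C$ and $m(U)$ isolated points. In particular, the empty set is related only to the empty set.

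We claim that if $U\sim U'$, any clopen splitting $U=U_1\sqcup U_2$ is matched by a splitting $U'=U_1'\sqcup U_2'$ with $U_i\sim U_i'$. If $U$ misses $L$, divide the dyadic measure and the isolated points of $U'$ as required. Otherwise, first split $U'$ with the correct traces on $L'$, taking $U_i'$ empty if $U_i$ misses $L$. A surplus of $\beta$ or $m$ can then occur only in a piece $U_i'$ that meets $L'$, and for such a piece $\beta(U_i)>0$. This piece contains infinitely many isolated points. Since $L'$ is closed and null, it also contains clopen subsets of $C\setminus L'$ of any dyadic measure less than its own. Transferring such points and sets to the other piece removes the surplus. This proves the claim.

Vaught's back-and-forth argument now gives a homeomorphism $h:J_L\to J_{L'}$ preserving $\beta$ and $m$ on clopen sets. Fix a finite clopen partition of $J_{L'}$. By \eqref{eq:count}, for large $n$ the maps $h\ell_L$ and $\ell_{L'}$ send equally many elements of $\Omega_n$ into each cell. So some permutation $g_n$ puts $h\ell_L(\omega)$ and $\ell_{L'}(g_n\omega)$ in the same cell for all $\omega\in\Omega_n$. Letting the mesh tend to zero slowly gives \eqref{eq:match}.
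\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Put $Y_L=Y_{\ell_L}$. It is the orbit closure in $X\times P^\Gamma$ of the point over $\bar x$, and this point is Borel in $L$. Hence the clopen algebra of $Y_L$ is Borel in $L$. Homeomorphic sets give conjugate flows by Lemmas~\ref{lem:count} and~\ref{lem:insert}.

Conversely, clopen sets separate the points of $X$. By Lemma~\ref{lem:rigid}, a conjugacy $Y_L\to Y_{L'}$ and its inverse therefore send fibres into fibres. Thus $J_L$ and $J_{L'}$ are homeomorphic, and so are $L$ and $L'$. Proposition~\ref{ext:groups}(i) completes the reduction.

Finally, $\Sigma$ has infinitely many disjoint translates, so $\Gamma\Sigma$ is null for every invariant probability measure. Off this set, $Y_L\to X$ is a Borel isomorphism. The assertions for amenable $\Gamma$ follow from Proposition~\ref{prop:skew} and the variational principle.
\end{proof}

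\section{Minimal subshifts}\label{sec:subshifts}

A finite window of one point of a minimal subshift already carries information about the whole subshift. The following proof compares the size of that window with the amount of information it would have to carry.

\begin{proof}[Proof of Theorem~\ref{thm:subshifts}]
Let $\mathbb F$ be the free group of rank three, and let $\mathcal S$ consist of its generators and their inverses. It acts on $\Theta=C^{\mathbb F}$ by the shift, preserving the uniform product measure $\mathbb P$. Suppose that $t\mapsto M_t$ is a Borel reduction of the orbit relation to conjugacy of minimal $\Gamma$-subshifts.

This map is countable-to-one. By the Lusin--Novikov theorem, there is a Borel $j:\Theta\to\N$ such that $t\mapsto(M_t,j(t))$ is injective. The \emph{label} of $t$ consists of $j(t)$, the alphabet of $M_t$, and, for each $s\in\mathcal S$, the first block code mapping $M_t$ onto $M_{st}$. It is Borel and takes countably many values. By Lusin's theorem there is a compact $\Theta_0$ with $\mathbb P(\Theta_0)>0.9$ on which $M_t$ and the label are continuous. Let $\mathcal L$ be the finite set of labels on $\Theta_0$, and let $A$ contain their alphabets. Let $D\ni1$ be a finite subset of $\Gamma$ containing the windows of their codes. Fix $k$ with $2^k>6|\mathcal L|$.

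For a label $l$ and a word $w\in2^k$, take the union of the $M_t$ over those $t\in\Theta_0$ that have label $l$ and satisfy $t(1)|_k=w$. This union is compact. Distinct minimal subshifts are disjoint, so for fixed $l$ these unions are pairwise disjoint. Hence there is a finite $W\subseteq\Gamma$ such that
\begin{equation}\label{eq:decode}
 \text{for $t\in\Theta_0$ and any $y\in M_t$, the label of $t$ and $y|_W$ determine $t(1)|_k$.}
\end{equation}

Let $\Theta_{i+1}$ consist of the $t\in\Theta_i$ such that $st\in\Theta_i$ for at least three $s\in\mathcal S$. Put $e_i=\sum_{s\in\mathcal S}\mathbb P(\Theta_i\cap s^{-1}\Theta_i)$. Then $e_0>4.8$ and $e_i-e_{i+1}\le4\,\mathbb P(\Theta_i\setminus\Theta_{i+1})$. So $e_i>0.8$ for all $i$, and $\Theta_\infty=\bigcap_i\Theta_i$ has positive measure. Every point of $\Theta_\infty$ has at least three generators leading back into $\Theta_\infty$.

Fix $t\in\Theta_\infty$ and $n$. The Cayley tree of $\mathbb F$ contains a full binary tree of depth $n$, rooted at $1$, whose $N=2^{n+1}-1$ vertices $g$ all satisfy $gt\in\Theta_0$. Choose $y\in M_t$. Record the tree, the labels of the points $gt$, and $y|_{D^nW}$. Applying the recorded codes along the path to $g$ gives the restriction to $W$ of a point of $M_{gt}$. By \eqref{eq:decode}, the record therefore determines $(gt)(1)|_k=t(g)|_k$ for all $N$ vertices. So each record is consistent with a set of measure at most $2^{-kN}$. Counting records gives
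\[
 \mathbb P(\Theta_\infty)\le\bigl(6|\mathcal L|2^{-k}\bigr)^N|A|^{|D^n||W|}.
\]
Subexponential growth gives $|D^n|=o(N)$, so the right side tends to zero. This is a contradiction.
\end{proof}

\section{Limitations}

Theorem~\ref{thm:soe} does not cover infinite entropy in a prescribed strong orbit equivalence class, because its proof starts from a subshift. For groups other than $\Z$, we do not control the orbit equivalence class. Theorem~\ref{thm:subshifts} settles only one alternative of Gao's question: we do not decide whether conjugacy of minimal subshifts is hyperfinite.

\end{document}
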